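# Vizing's 2-factor conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1965 Vizing conjectured that every edge-chromatic critical graph has a 2-factor. We disprove this for every maximum degree $\Delta\ge 22$. Our counterexamples are triangle-free and have minimum degree $\Delta-1$, and every collection of disjoint cycles in them misses a positive proportion of the vertices. We also show that the toughness of a $\Delta$-critical graph can be of order $1/\Delta$, the smallest order possible. The main tool is that the relations expressible by edge-colouring gadgets are closed under union.

## 1. Introduction

Graphs are finite and simple. Multigraphs may have parallel edges but no loops, and two parallel edges form a cycle. A graph is *$\Delta$-critical* if it has maximum degree $\Delta$, it has no $\Delta$-edge-colouring, and every proper subgraph has one.

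The simplest reason for a graph $G$ of order $n$ to need more than $\Delta$ colours is that it is *overfull*, meaning $|E(G)|>\Delta\lfloor n/2\rfloor$. Much of the theory asks when critical graphs are overfull, and which properties of overfull critical graphs hold for all critical graphs. One of the oldest questions of the second kind is the following.

**Conjecture (Vizing [16], 1965).** *Every $\Delta$-critical graph has a 2-factor, that is, a spanning 2-regular subgraph.*

### Previous results

Grünewald and Steffen [7] proved the conjecture for overfull critical graphs. Luo and Zhao [12] proved it for $\Delta\ge 6n/7$, Chen and Shan [5] for $\Delta\ge n/2$, and Kanno and Shan [9] for $3/2$-tough graphs with $\Delta\ge n/3$.

Cao, Chen and Shan [2] showed that a critical graph with $\Delta>n/2+1$ is overfull if some vertex of degree $\Delta$ has at most two neighbours of degree $\Delta$. Following work of Chen, McDonald and Shan [4], Chen, Folz and Shan [3] recently showed that, for large $n$, every critical graph with $\Delta\ge 2\lfloor (n-1)/8\rfloor$ is overfull. This settles the Overfull Conjecture for large graphs, and gives the widest degree range in which the 2-factor conjecture is known.

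For general critical graphs only weaker factors were known to exist. Klopp and Steffen [10] proved that there is a path factor. Steffen and Wolf [14] proved that there is an *even factor* (a spanning subgraph with all degrees even and positive) if at most $2\Delta-6$ vertices have degree two. See [1] for a survey.

### New results

**Theorem 1.** *For every $\Delta\ge22$ there are a constant $\varepsilon>0$ and infinitely many $\Delta$-critical graphs $G$ in which every 2-regular subgraph misses at least $\varepsilon|V(G)|$ vertices. These graphs can be chosen triangle-free and with minimum degree $\Delta-1$. In particular, Vizing's 2-factor conjecture is false.*

The *toughness* of a non-complete graph $G$ is the minimum of $|S|/c(G-S)$ over all vertex sets $S$ for which the number $c(G-S)$ of components of $G-S$ is at least two. Critical graphs are 2-connected (see [15]). So every component of $G-S$ sends at least two edges to $S$, and a $\Delta$-critical graph has toughness at least $2/\Delta$. This trivial bound has the right order.

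**Theorem 2.** *For every $\Delta\ge3$ there are infinitely many $\Delta$-critical graphs that have toughness at most $20/(\Delta-1)$, and in which every even factor has a vertex of degree at least $(\Delta-1)/10$.*

### Outline

We build a multigraph with a large set $X$ of vertices of degree two. In any colouring, a control gadget must select one vertex of $X$, and it then forces both edges at that vertex to have the same colour. So there is no colouring. However, deleting any one vertex of $X$ makes that selection harmless. Hence all of $X$ survives in every minimal non-colourable subgraph.

The control gadget reaches $X$ only through a much smaller set $S$, and every cycle contains at least as many vertices of $S$ as of $X$. So disjoint cycles cannot cover $X$.

Sections 2 and 3 prove a general closure theorem that supplies the gadgets. Section 4 constructs the multigraph, and Section 5 turns it into a simple graph. The proofs of Theorems 1 and 2 use no outside results except the edge-colouring theorems of König and Vizing.

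## 2. Gadgets

Fix an integer $k\ge3$ and write $[k]=\{1,\dots,k\}$. A *colouring* always means a proper edge-colouring with colours from $[k]$.

A *gadget* is a multigraph together with some half-edges, each incident with one vertex, such that every vertex meets at most $k$ edges and half-edges in total. The half-edges are partitioned into labelled *ports*, and all half-edges of a port meet the same vertex. A colouring of a gadget colours its edges and half-edges so that those meeting a common vertex get distinct colours.

The *value* of a port in a colouring is its set of colours. Thus the value of a port of size $m$ is an $m$-subset of $[k]$. We identify a colour with the corresponding one-element set. A gadget *realizes* the relation consisting of all tuples of port values that occur in its colourings. A relation is *realizable* if some gadget realizes it.

We use two operations.

- To *attach* a port to a vertex $v$ outside the gadget, turn its half-edges into edges ending at $v$.
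- To *join* two ports of the same size $m$, add two new vertices with $k-m$ parallel edges between them, and attach one port to each. A colouring extends to the new edges exactly when the two ports have the same value.

Every variable below ranges over the subsets of $[k]$ of one fixed size. The notation $A\sqcup B$ denotes the union and also asserts that $A$ and $B$ are disjoint. In particular, for colours $a,b$, writing $a\sqcup b$ asserts $a\ne b$. Symmetric difference is denoted by $\oplus$.

**Lemma 3.**

(a) *The relation "$A_1,\dots,A_r$ are pairwise disjoint" is realizable if the sizes sum to at most $k$. The relation*
$$A_1\sqcup\dots\sqcup A_r=B_1\sqcup\dots\sqcup B_s$$
*is realizable if both sides have the same total size $m\le k$.*

(b) *Consider a finite system of realizable conditions whose variables are divided into visible and hidden ones. Suppose that each visible variable occurs at most once and each hidden variable at most twice. Then the set of assignments to the visible variables that extend to a solution is realizable.*

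*Proof.* (a) For the first relation put all ports at one vertex. For the second take two vertices joined by $k-m$ parallel edges, and put the ports $A_i$ at one and the ports $B_j$ at the other.

(b) Take disjoint gadgets for the conditions. If a hidden variable occurs twice, join its two ports. If it occurs once, delete its port; every colouring extends to the deleted half-edges because degrees are at most $k$. If a visible variable does not occur, add a new vertex carrying a port for it. ∎

We use Lemma 3 without further mention. The bounds on the number of occurrences can be read directly from each displayed system.

## 3. Realizable relations are closed under union

**Theorem 4.** *If $R$ and $R'$ are realizable relations on the same variables, then $R\cup R'$ is realizable.*

We first prove this for variables of size two. We then show that a colour can be transmitted by three such variables.

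### 3.1. A junction

The next gadget is a form of the inverter that Holyer [8] used for $k=3$, and that Leven and Galil [11] used for general $k$, in their NP-completeness proofs. We need its exact relation, so we give a full construction.

**Lemma 5.** *The following relation on a 2-set $P$ and colours $a,b,c,d$ is realizable:*
$$\mathsf J(P;a,b;c,d):\qquad \bigl(P=\{a,b\}\text{ and }c=d\bigr)\quad\text{or}\quad\bigl(a=b\text{ and }P=\{c,d\}\bigr).$$

*Proof.* For $2\le m\le k-1$ we first define a relation $\mathsf T_m(c,D;c',D';f)$, where $c,c',f$ are colours, $|D|=m$ and $|D'|=m-1$. It is given by the system
$$D=U\sqcup\alpha,\qquad U\sqcup\beta=V\sqcup f,\qquad V\sqcup\gamma=D'\sqcup\alpha,\qquad c\sqcup\gamma=c'\sqcup\beta, \tag{1}$$
with hidden colours $\alpha,\beta,\gamma$ and hidden $(m-1)$-sets $U,V$. So $\mathsf T_m$ is realizable. We claim that all its tuples satisfy
$$c\oplus D\oplus c'\oplus D'\oplus f=\varnothing, \tag{2}$$
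$$c\in D\ \Longrightarrow\ c'\in D'. \tag{3}$$

Each hidden variable occurs twice, so adding the equations (1) modulo 2 gives (2).

For (3), suppose $c\in D$. We have $\alpha\in V\cup\{\gamma\}\subseteq U\cup\{\beta,\gamma\}$ and $\alpha\notin U$, so $\alpha\in\{\beta,\gamma\}$. The last equation of (1) leaves two cases.

- Suppose $c=c'$ and $\beta=\gamma\ne c$. Then $\alpha=\beta=\gamma$, so $V=D'$ and $D=D'\sqcup f$. Since $\alpha\in D\setminus D'$, we get $f=\alpha\ne c$. Hence $c'=c\in D'$.
- Suppose $\beta=c$ and $\gamma=c'\ne c$. Then $c\in D\setminus U$, so $\alpha=c\ne\gamma$. The third equation gives $c'=\gamma\in D'$.

This proves (3). Substitution in (1) shows that $\mathsf T_m$ contains every tuple of each of the following types.

| Type | Tuple | Witness $(\alpha,\beta,\gamma,U,V)$ |
|---|---|---|
| I | $c'=c\ne f$ and $D=D'\sqcup f$ | $(f,f,f,D',D')$ |
| II, for $m=2$ | $c'\ne c$, $D=\{c,f\}$, $D'=\{c'\}$ | $(c,c,c',\{f\},\{c\})$ |
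| III, for $m=k-1$ | $c'\ne c$, $D=[k]\setminus\{c\}$, $D'=[k]\setminus\{c',f\}$ | $(c',c,c',D\setminus\{c'\},D')$ |

Now we chain these relations. Take colours $c_m$ and $m$-sets $D_m$ for $1\le m\le k-1$, where $c_{k-1}$, $c_1$, $D_1$ are other names for the visible variables $a$, $c$, $d$ respectively. Impose
$$b\notin D_{k-1},\qquad \mathsf T_m(c_m,D_m;c_{m-1},D_{m-1};f_m)\quad(2\le m\le k-1),$$
and require $P,f_2,\dots,f_{k-1}$ to be pairwise disjoint. All variables except $P,a,b,c,d$ are hidden. We show that this system defines $\mathsf J$.

In any solution, $D_{k-1}=[k]\setminus\{b\}$ and $\{f_2,\dots,f_{k-1}\}=[k]\setminus P$. Adding the identities (2) therefore gives
$$a\oplus b\oplus c\oplus d=P.$$
If $a=b$, then $P=\{c,d\}$. If $a\ne b$, then $a\in D_{k-1}$. Repeated use of (3) gives $c=d$, and so $P=\{a,b\}$.

Conversely, take a tuple in $\mathsf J$, and let $f_2,\dots,f_{k-1}$ list $[k]\setminus P$.

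- If $P=\{a,b\}$ and $c=d$, put $c_m=a$ and $D_m=\{a,f_2,\dots,f_m\}$ for $m\ge2$. The steps with $m\ge3$ have type I. The step $m=2$ has type I if $c=a$, and type II otherwise.
- If $a=b$ and $P=\{c,d\}$, put $D_{k-1}=[k]\setminus\{a\}$, and put $c_m=c$ and $D_m=\{d,f_2,\dots,f_m\}$ for $m\le k-2$. The steps with $m\le k-2$ have type I. The step $m=k-1$ has type I if $a=c$, and type III otherwise. ∎

### 3.2. Variables of size two

As in Holyer's reduction, a cyclic arrangement of inverters synchronizes many choices.

**Lemma 6.** *Theorem 4 holds when all variables have size two.*

*Proof.* Let the variables be $Q=(Q_1,\dots,Q_n)$. We may assume that $n\ge1$ and that $R,R'$ are nonempty. Introduce hidden 2-sets $Y_i,Y_i',Z_i$, and write
$$(P_1,\dots,P_{4n})=(Y_1,Q_1,Y_1',Z_1,\ \dots,\ Y_n,Q_n,Y_n',Z_n).$$
With further hidden colours $a_i,b_i$, indexed modulo $4n$, impose
$$Y\in R,\qquad Y'\in R',\qquad \mathsf J(P_i;a_i,b_i;a_{i+1},b_{i+1})\quad(1\le i\le 4n).$$

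In a solution, equal and unequal pairs $(a_i,b_i)$ alternate around the cycle. Whenever $a_i\ne b_i$, we have $P_{i-1}=\{a_i,b_i\}=P_i$. Thus the $\mathsf J$-conditions imply one of
$$P_1=P_2,\ P_3=P_4,\ \dots\qquad\text{or}\qquad P_2=P_3,\ P_4=P_5,\ \dots,\ P_{4n}=P_1.$$
Conversely, either list of equalities allows us to choose the $a_i,b_i$ so that all the $\mathsf J$-conditions hold.

The first list gives $Q=Y\in R$, and the second gives $Q=Y'\in R'$. If $Q\in R$, we satisfy the first list by taking $Y=Q$, any $Y'\in R'$, and $Z_i=Y_i'$. If $Q\in R'$, we satisfy the second by taking $Y'=Q$, any $Y\in R$, and $Z_i=Y_{i+1}$, where $Y_{n+1}=Y_1$. ∎

### 3.3. Transmitting a colour by three unordered pairs

Let $\mathbf P=(P_1,P_2,P_3)$ be a triple of 2-sets. Define $\mathsf{Enc}(b;\mathbf P)$, with hidden colours $c_1,c_2,c_3$, by
$$P_1=b\sqcup c_1,\qquad P_2=c_1\sqcup c_2,\qquad P_3=c_2\sqcup c_3. \tag{4}$$
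Define $\mathsf{Dec}(a;\mathbf P)$, with hidden colours $\ell_1,\ell_2,\ell_3,r,s,d$, by
$$P_1=\ell_3\sqcup s,\qquad P_2\sqcup r=P_3\sqcup\ell_1,\qquad \ell_1\sqcup s=\ell_2\sqcup a,\qquad \ell_2\sqcup r=\ell_3\sqcup d. \tag{5}$$
Both relations are realizable. (Systems (1), (4) and (5) come from cutting up the Petersen graph with suitable edges multiplied, but the proofs do not use this.)

**Lemma 7.**

(a) *If $\mathsf{Enc}(b;\mathbf P)$ and $\mathsf{Dec}(a;\mathbf P)$ both hold, then $a=b$.*

(b) *If $a,g,g'$ are distinct colours and $\mathbf P=(\{a,g\},\{g,g'\},\{g',a\})$, then $\mathsf{Enc}(a;\mathbf P)$ and $\mathsf{Dec}(a;\mathbf P)$ both hold.*

*Proof.* (a) Substitute (4) in the second equation of (5) and cancel $c_2$. This gives $c_1\sqcup r=c_3\sqcup\ell_1$. Together with the last equation of (5), we obtain
$$r\ne c_1,\qquad \ell_1\in\{c_1,r\},\qquad r\neq \ell_2,\qquad \ell_3\in\{\ell_2,r\}.$$
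Since $\{s,\ell_3\}=P_1=\{b,c_1\}$, there are two cases.

- Suppose $s=b$ and $\ell_3=c_1$. Then $\ell_3\ne r$, so $\ell_2=\ell_3\ne s$. The third equation of (5) gives $a=s=b$.
- Suppose $s=c_1$ and $\ell_3=b$. Since $\ell_1\ne s$, we have $\ell_1=r\ne\ell_2$. The third equation of (5) gives $a=r$ and $\ell_2=s\ne\ell_3$. Hence $b=\ell_3=r=a$.

(b) Take $(c_1,c_2,c_3)=(g,g',a)$, $\ell_1=\ell_2=\ell_3=g$ and $r=s=d=a$. ∎

*Proof of Theorem 4.* First suppose that all $n$ variables are colours. Let $\widehat R$ be the relation on $\mathbf P^1,\dots,\mathbf P^n$ defined, with hidden $a_1,\dots,a_n$, by
$$(a_1,\dots,a_n)\in R,\qquad \mathsf{Dec}(a_i;\mathbf P^i)\quad(1\le i\le n).$$
Define $\widehat{R'}$ in the same way. By Lemma 6, $\widehat R\cup\widehat{R'}$ is realizable. Therefore so is the relation on $b_1,\dots,b_n$ defined, with hidden $\mathbf P^i$, by
$$(\mathbf P^1,\dots,\mathbf P^n)\in\widehat R\cup\widehat{R'},\qquad \mathsf{Enc}(b_i;\mathbf P^i)\quad(1\le i\le n).$$
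This relation is contained in $R\cup R'$ by Lemma 7(a), and contains $R\cup R'$ by Lemma 7(b).

In general, replace each variable $A$ of size $m$ in both $R$ and $R'$ by $m$ colours, by adding the condition $A=a_1\sqcup\dots\sqcup a_m$ and hiding $A$. Take the union of the two resulting relations. Then recover the set variables by the same equations, this time hiding the colours. ∎

## 4. The multigraph

Call a multigraph *$k$-minimal* if it has maximum degree at most $k$, it has no colouring, and every proper subgraph has one. By Vizing's theorem, a simple $k$-minimal graph has maximum degree exactly $k$, and so is $k$-critical.

**Proposition 8.** *For each $k\ge3$ there are a constant $C$ and arbitrarily large $k$-minimal multigraphs $H$ with disjoint vertex sets $S,X$ such that:*

(a) *$|V(H)|\le C|X|$ and $|S|\le\frac{20}{k-1}|X|$;*

(b) *$S\cup X$ is independent, and every vertex of $X$ has degree at most two;*

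(c) *the vertices of $X$ lie in distinct components of $H-S$, and none lies on a cycle of $H-S$.*

Throughout this section, $p=\lfloor k/2\rfloor$ and $q=k-1$.

### 4.1. Cells and arrays

By Theorem 4 there is a gadget with nine ports of size one,
$$b,\quad u_1,u_1',\quad u_2,u_2',\quad u_3,u_3',\quad w,w',$$
that realizes the union of the two relations
$$\begin{aligned}
\textit{idle:}&\qquad u_1=u_1',\quad u_2=u_2',\quad u_3=u_3';\\
\textit{active:}&\qquad b=u_1,\quad u_1'=u_2,\quad u_2'=u_3,\quad w=w'.
\end{aligned}$$
Variables not mentioned in a relation are unrestricted in it. Fix such a gadget and call it a *cell*.

An *array* has $pq$ disjoint cells $K_{ij}$, with row index $i\in[p]$ and column index $j\in[q]$. It also has $6p+2q$ further vertices, called *hubs*:
$$y_{ih},\,y'_{ih}\quad(i\in[p],\ h\in[3]),\qquad\qquad z_j,\,z_j'\quad(j\in[q]).$$
Attach the ports $u_h,u_h',w,w'$ of $K_{ij}$ to $y_{ih},y'_{ih},z_j,z'_j$ respectively. The remaining port of $K_{ij}$ is called $b_{ij}$.

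Finally, give $y_{ih}$ and $y'_{ih}$ ports $v_{ih}$ and $v'_{ih}$ of size one, and give $z_j$ and $z_j'$ ports $W_j$ and $W_j'$ of size $k-p$. Every hub now has degree $k$, counting half-edges. Write $\mathbf v$ for the list of all ports at hubs.

For $(i,j)\in[p]\times[q]$, define the relation $\mathsf{Sel}_{ij}(a;\mathbf v)$, with hidden $\mathbf P$, by
$$P_h=v_{ih}\sqcup v'_{ih}\quad(h\in[3]),\qquad \mathsf{Dec}(a;\mathbf P),\qquad W_l\cup W_l'=[k]\quad(l\ne j). \tag{6}$$
This is realizable. Indeed, $W_l\cup W_l'=[k]$ holds exactly when there are $p$-sets $A,A'$ with $A\cap W_l=A'\cap W'_l=A\cap A'=\varnothing$. These three conditions are realizable because $2p\le k$.

The next lemma says that this condition on the hubs reads the colour $b_{ij}$, while placing no restriction on the other ports $b_{i'j'}$.

**Lemma 9.** *Let $(i,j)\in[p]\times[q]$.*

(a) *If a colouring of the array satisfies $\mathsf{Sel}_{ij}(a;\mathbf v)$, then $b_{ij}=a$.*

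(b) *Every assignment of colours to all $pq$ ports $b_{i'j'}$ extends to a colouring of the array that satisfies $\mathsf{Sel}_{ij}(b_{ij};\mathbf v)$.*

*Proof.* (a) Let $l\ne j$. If $K_{il}$ were active, the common colour of its edges to $z_l$ and $z_l'$ would belong to neither $W_l$ nor $W_l'$, contrary to (6). So all $k-2$ cells of row $i$ other than $K_{ij}$ are idle.

For each $h\in[3]$, these cells therefore use the same $k-2$ colours at $y_{ih}$ as at $y'_{ih}$. Let $u_h,u_h'$ denote the port values of $K_{ij}$. Comparing the two remaining colours at these hubs gives
$$\{u_h,v_{ih}\}=\{u_h',v'_{ih}\}.$$
By (6), $v_{ih}\ne v'_{ih}$. Hence $u_h=v'_{ih}$ and $u_h'=v_{ih}$, so $P_h=u_h\sqcup u_h'$.

In particular $K_{ij}$ is not idle, so it is active. Thus $\mathsf{Enc}(b_{ij};\mathbf P)$ holds, with $c_h=u_h'$. Lemma 7(a) gives $b_{ij}=a$.

(b) Put $a=b_{ij}$ and choose $g,g'$ so that $a,g,g'$ are distinct. We colour the edges and half-edges at the hubs.

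*Row $i$.* At $K_{ij}$ put
$$(u_1,u_1',u_2,u_2',u_3,u_3')=(a,g,g,g',g',a),$$
and put $v_{ih}=u_h'$ and $v'_{ih}=u_h$. For each $h$, distribute the $k-2$ colours outside $\{u_h,u_h'\}$ among the other cells of the row, one to each. Each of these cells uses its colour on both its edge to $y_{ih}$ and its edge to $y'_{ih}$.

*Rows $i'\ne i$.* The cell $K_{i'l}$ uses colour $l$ on its six edges to the hubs of its row. All ports $v_{i'h},v'_{i'h}$ get colour $k$.

*Columns.* For every $i'\in[p]$ and $l\in[q]$, the edge from $K_{i'l}$ to $z_l$ gets colour $i'$. The edge from $K_{i'l}$ to $z_l'$ gets colour $i'$ if $l=j$, and colour $p+i'$ otherwise. The ports $W_l,W_l'$ take the remaining colours at their hubs.

The colours at each hub are distinct. The port values of $K_{ij}$ satisfy the active relation, and those of every other cell satisfy the idle relation. So the colouring extends into all cells. Condition (6) holds by Lemma 7(b) and the choice of colours in the columns. ∎

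### 4.2. Proof of Proposition 8

By Theorem 4 there is a *control gadget* of the following kind. It has two lists of ports $\mathbf v,\tilde{\mathbf v}$, each with the same sizes as the hub ports of an array, and four further ports $e,e',o,o'$ of size one. It realizes the union of these $pq+2$ relations:

- $(\mathrm C_{ij})$, for each $(i,j)\in[p]\times[q]$: there is a colour $a$ with $\mathsf{Sel}_{ij}(a;\mathbf v)$ and $\mathsf{Sel}_{ij}(a;\tilde{\mathbf v})$;
- $e\ne e'$;
- $o=o'$.

The last two relations serve only to let us chain many copies together.

A *unit* consists of one control gadget, two arrays, and $pq$ new vertices $x_{ij}$. Join the hub ports of the two arrays to $\mathbf v$ and $\tilde{\mathbf v}$ respectively. Attach to $x_{ij}$ the port $b_{ij}$ of the first array and the corresponding port $\tilde b_{ij}$ of the second.

For $t\ge1$, form a multigraph $G_t$ from a sequence of $t$ units, as follows.

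- Join the ports $e,e'$ of the first unit to each other.
- Join the ports $o,o'$ of each unit but the last to the ports $e,e'$, respectively, of the next unit.
- Attach the ports $o,o'$ of the last unit to one new vertex.

Then $G_t$ has no half-edges and has maximum degree at most $k$. Let $S_0$ be the set of all hubs, and let $X$ be the set of the vertices $x_{ij}$ of all units.

**Claim 1.** *$G_t$ has no colouring.*

In a colouring, the first unit has $e=e'$ and the last has $o\ne o'$. Consider the first unit with $o\ne o'$. It also has $e=e'$, so its control gadget satisfies some $(\mathrm C_{ij})$. By Lemma 9(a), $b_{ij}=\tilde b_{ij}$. So the two edges at $x_{ij}$ have the same colour, a contradiction.

**Claim 2.** *$G_t-x$ has a colouring for every $x\in X$.*

Let $x$ be the vertex $x_{ij}$ of unit $s$. In all units give colour 1 to every port $b_{i'j'}$ and colour 2 to every port $\tilde b_{i'j'}$, except that $\tilde b_{ij}$ gets colour 1 in unit $s$. Colour every array by Lemma 9(b), applied with $(i,j)$.

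Give the values $(1,1)$ to the pairs $(e,e')$ of units $1,\dots,s$ and to the pairs $(o,o')$ of units $1,\dots,s-1$. Give the values $(1,2)$ to all other such pairs.

The control gadgets before unit $s$ have $o=o'$, and those after it have $e\ne e'$. The control gadget of unit $s$ satisfies $(\mathrm C_{ij})$ with $a=1$. So the colouring extends into all control gadgets and all joins. Its only conflict is at $x$, which proves the claim.

By Claim 1, $G_t$ has a $k$-minimal subgraph $H$. By Claim 2, $X\subseteq V(H)$. Put $S=S_0\cap V(H)$.

We have $|X|=tpq$, so $H$ is arbitrarily large. The order of $G_t$ is at most $t$ times a constant depending only on $k$. Moreover,
$$\frac{|S|}{|X|}\le\frac{2(6p+2q)}{pq}=\frac{12}{q}+\frac4p\le\frac{20}{k-1}.$$
This proves (a). Part (b) is immediate from the construction.

In $G_t-S_0$, the only edge leaving a cell is its edge to $X$. So the component containing a vertex $x\in X$ lies within $x$ and its two cells, and both edges at $x$ are bridges of that component. Thus (c) holds for $G_t$ and $S_0$, and it passes to the subgraph $H$. ∎

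## 5. Simple graphs

To *extend* a vertex $v$ of a multigraph of maximum degree at most $k$, replace $v$ by a complete bipartite graph with sides $A_v$ and $B_v$ of sizes $k$ and $k-1$. The edges that met $v$ are reattached to distinct vertices of $A_v$. We call the edges of the original multigraph *old*.

This operation is due to Meredith [13]. Its effect on criticality is known [6], and it has been used before to reformulate the 2-factor conjecture [1]. We prove the form we need.

**Lemma 10.** *Extending a vertex of a $k$-minimal multigraph gives a $k$-minimal multigraph.*

*Proof.* Let $H'$ be obtained from $H$ by extending $v$, and write $A=A_v$ and $B=B_v$. In a colouring of the new $K_{k,k-1}$, every colour class covers $B$ and so misses exactly one vertex of $A$. In a colouring of $H'$, the old edges at $A$ would therefore have distinct colours. This would give a colouring of $H$, so $H'$ has no colouring.

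Since $H'$ has no isolated vertex, it remains to colour $H'-e$ for each edge $e$. Let $K$ be the copy of $K_{k,k}$ obtained by adding an auxiliary vertex $b_0$ to $B$.

Suppose $e$ is old, and colour $H-e$. Colour $K$, and permute its colours so that each edge $ab_0$ has the colour of the old edge at $a$, if there is one in $H-e$. Deleting $b_0$ gives a colouring of $H'-e$.

Now let $e=ab$ with $a\in A$ and $b\in B$. Choose an edge $g$ of $H$ at $v$, colour $H-g$, and give $g$ a colour $\alpha$ that is absent at its other end. Exactly two edges at $v$ now have colour $\alpha$, and there is no other conflict. Consequently some colour $\beta$ is absent at $v$. Let these two edges be attached to $a_1,a_2\in A$, named so that $a\ne a_2$.

Take a Hamilton cycle of $K$ that contains the path $a_2b_0a_1b$, and also contains the edge $ba$ if $a\ne a_1$. Colour it alternately with $\alpha$ and $\beta$, with $\alpha$ on $a_2b_0$. By König's theorem the rest of $K$ can be coloured with the other $k-2$ colours. Permute those colours so that, for each $a'\in A\setminus\{a_1,a_2\}$ with an old edge, $a'b_0$ has the colour of that edge.

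Delete $b_0$ and the edge $ab$. If $a\ne a_1$, then $\beta$ is now absent at both $a_1$ and $b$, and we recolour $a_1b$ from $\alpha$ to $\beta$. In either case no new edge at $a_1$ or $a_2$ has colour $\alpha$. So we have a colouring of $H'-e$. ∎

**Lemma 11.** *Suppose $H,S,X$ satisfy Proposition 8(c). If $F$ is a spanning subgraph of $H$ with all degrees even (possibly zero), then*
$$\sum_{x\in X}d_F(x)\le\sum_{s\in S}d_F(s).$$

*Proof.* The edges of $F$ split into cycles, so it suffices to show that every cycle has at least as many vertices in $S$ as in $X$. A cycle that avoids $S$ also avoids $X$. If a cycle has $r\ge1$ vertices in $S$, deleting them leaves at most $r$ paths, and each path contains at most one vertex of $X$. ∎

*Proof of Theorem 1.* Let $k=\Delta\ge22$ and take $H,S,X$ from Proposition 8. Extend every vertex of $H$ to obtain $G$. The old edges form a matching in $G$, so $G$ is simple and triangle-free. It is $\Delta$-critical by Lemma 10. All its degrees are $\Delta$ or $\Delta-1$, and degree $\Delta-1$ occurs in $A_x$ for each $x\in X$.

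Let $L$ be a 2-regular subgraph of $G$. Let $F$ be the spanning subgraph of $H$ formed by the old edges of $L$. For $v\in V(H)$, counting the edges of $L$ between $A_v$ and $B_v$ gives
$$d_F(v)=2|A_v\cap V(L)|-2|B_v\cap V(L)|.$$
So $d_F(v)$ is even. If $L$ misses $m_v$ vertices of $A_v\cup B_v$, the same identity gives
$$2-2m_v\le d_F(v)\le 2+2m_v.$$
By Lemma 11,
$$\sum_{x\in X}(1-m_x)\le\sum_{s\in S}(1+m_s).$$
Hence the number of vertices missed by $L$ is at least
$$|X|-|S|\ \ge\ \Bigl(1-\frac{20}{k-1}\Bigr)|X|\ \ge\ \frac{|X|}{21}\ \ge\ \frac{|V(G)|}{21\,C\,(2k-1)}.$$
Since $H$ can be arbitrarily large, there are infinitely many such graphs. ∎

*Proof of Theorem 2.* Let $k=\Delta$ and take $H,S,X$ from Proposition 8 with $|X|\ge2$. This time extend only the vertices outside $S\cup X$. Since $S\cup X$ is independent, the resulting graph $G$ is simple. It is $\Delta$-critical by Lemma 10.

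Property (c) still holds in $G$. Indeed, on contracting the new bipartite graphs, a path in $G-S$ between two vertices of $X$ would become a walk between them in $H-S$. Likewise, a cycle of $G-S$ through $x\in X$ would become a closed trail in $H-S$, and this contains a cycle through $x$.

So $G-S$ has at least $|X|$ components, and the toughness of $G$ is at most $|S|/|X|\le 20/(\Delta-1)$.

If $F$ is an even factor of $G$, Lemma 11 gives $\sum_{s\in S}d_F(s)\ge2|X|$. Hence some $s\in S$ has $d_F(s)\ge 2|X|/|S|\ge(\Delta-1)/10$. ∎

## 6. What remains open

We have not optimized the constant 22, and we do not decide the 2-factor conjecture for $3\le\Delta\le21$.

The 2-factor conjecture would have implied Vizing's conjecture that a critical graph of order $n$ has independence number at most $n/2$. It would also have implied the conjecture of Bej and Steffen [1] that every critical graph has an even factor. We decide neither of these. Theorem 1 shows that neither can be proved in general by finding 2-factors. Theorem 2 shows that the second cannot hold with an absolute bound on the degrees of the factor.

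## References

1. S. Bej and E. Steffen, Factors of edge-chromatic critical graphs: a brief survey and some equivalences, *Lecture Notes of Seminario Interdisciplinare di Matematica* 14 (2017), 37–48.
2. Y. Cao, G. Chen and S. Shan, Overfullness of critical class 2 graphs with a small core degree, arXiv:2008.08135 (2020).
3. G. Chen, F. Folz and S. Shan, A sharp form of the Overfull Conjecture, arXiv:2611.32763 (2026).
4. G. Chen, J. McDonald and S. Shan, Towards the Overfull Conjecture II, arXiv:2607.02270 (2026).
5. G. Chen and S. Shan, Vizing's 2-factor conjecture involving large maximum degree, *J. Graph Theory* 86 (2017), 422–438.
6. S. Grünewald and E. Steffen, Chromatic-index-critical graphs of even order, *J. Graph Theory* 30 (1999), 27–36.
7. S. Grünewald and E. Steffen, Independent sets and 2-factors in edge-chromatic-critical graphs, *J. Graph Theory* 45 (2004), 113–118.
8. I. Holyer, The NP-completeness of edge-coloring, *SIAM J. Comput.* 10 (1981), 718–720.
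9. J. Kanno and S. Shan, Vizing's 2-factor conjecture involving toughness and maximum degree conditions, *Electron. J. Combin.* 26(2) (2019), P2.17.
10. A. Klopp and E. Steffen, Fractional matchings, component-factors and edge-chromatic critical graphs, *Graphs Combin.* 37 (2021), 559–580.
11. D. Leven and Z. Galil, NP completeness of finding the chromatic index of regular graphs, *J. Algorithms* 4 (1983), 35–44.
12. R. Luo and Y. Zhao, A sufficient condition for edge chromatic critical graphs to be Hamiltonian—an approach to Vizing's 2-factor conjecture, *J. Graph Theory* 73 (2013), 469–482.
13. G. H. J. Meredith, Regular $n$-valent $n$-connected nonHamiltonian non-$n$-edge-colorable graphs, *J. Combin. Theory Ser. B* 14 (1973), 55–60.
14. E. Steffen and I. H. Wolf, Even factors in edge-chromatic-critical graphs with a small number of divalent vertices, arXiv:2109.11447 (2021).
15. M. Stiebitz, D. Scheide, B. Toft and L. M. Favrholdt, *Graph Edge Coloring: Vizing's Theorem and Goldberg's Conjecture*, Wiley, 2012.
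16. V. G. Vizing, The chromatic class of a multigraph, *Kibernetika (Kiev)* 1965, no. 3, 29–39.
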